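\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\rk}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Kk}{\mathcal K}
\newcommand{\PW}{\mathcal{PW}}
\newcommand{\bs}{\backslash}
\newcommand{\Ff}{F^{\mathrm{fin}}}

\begin{document}

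\title[Eta invariants in arbitrary rank]{Eta invariants and zeta functions of odd type for locally symmetric spaces of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study eta invariants of locally homogeneous Dirac operators over congruence quotients of symmetric spaces of arbitrary real and rational rank. We show that the local trace of the odd heat kernel is integrable without regularization, that its unipotent and elliptic terms vanish, and that the eta function is regular at the origin. We then express the eta invariant by the value at zero of a zeta function of odd type. This extends the formula proved by Millson and Moscovici--Stanton for compact spaces, and by Park for hyperbolic manifolds with cusps. In higher rank the zeta function has a factor coming from the cusps. We determine this factor, give conditions under which it is trivial, and show by an example that the formula is false without it.
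\end{abstract}

\maketitle

\section{Introduction}

Millson \cite{Mi} discovered that the eta invariant of the odd signature operator on a closed hyperbolic manifold can be read off from the closed geodesics: it is $1/\pi i$ times the logarithm of the central value of a Selberg zeta function of odd type. Moscovici and Stanton \cite{MS} extended this to Dirac operators on compact locally symmetric spaces of any rank. Bismut \cite{Bi} gave another computation of their orbital integrals, and Li \cite{Li} proved an equivariant version. Park \cite{Pa} proved Millson's formula for the spin Dirac operator on hyperbolic manifolds with cusps, under a neatness assumption. He also raised the problem of treating general locally symmetric spaces of finite volume. The later work on the noncompact case that we know of, such as \cite{GMP} and \cite{Pf}, concerns real hyperbolic spaces only.

In this paper we treat this problem for congruence quotients of any rank. Three difficulties arise which are absent in rank one. The continuous spectrum has multidimensional parts, and there is no gap at zero. The unipotent terms, which Park handles by an explicit Fourier transform, involve all the weighted orbital integrals of Arthur. Finally, closed geodesics can move into the cusps, so that weighted orbital integrals also occur at elements of positive length. Matz and M\"uller \cite{MM} used Arthur's trace formula to define analytic torsion on these spaces, for twists which have a spectral gap. We use the same trace formula, and evaluate all its real weighted orbital integrals for our test functions.

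Let us state the results. Let $\bG$ be a connected, simply connected, semisimple group over $\Q$, none of whose $\Q$-simple factors is compact over $\R$. Let $K$ be a maximal compact subgroup of $G=\bG(\R)$ and $\mathfrak g=\mathfrak k\oplus\fp$ the Cartan decomposition. For an open compact subgroup $K_f\subset\bG(\A_f)$ put
\[
\Gamma=\bG(\Q)\cap K_f,\qquad X=\Gamma\bs G/K,
\]
with the metric given by a multiple of the Killing form. We do not assume that $\Gamma$ is neat or torsion free. By the arithmeticity theorem of Margulis, every irreducible locally symmetric space of noncompact type, finite volume and rank at least two is commensurable with such an $X$.

A \emph{Clifford module} is a finite dimensional unitary representation $(\tau,V)$ of $K$ with an equivariant linear map $c$ from $\fp$ to skew-adjoint operators on $V$ such that $c(Z)^2=-|Z|^2$. It defines the Dirac operator $D=\sum c(X_i)X_i$ on $(C^\infty(G)\otimes V)^K$, where $\{X_i\}$ is an orthonormal basis of $\fp$. Let $\Dd$ be the induced operator on $X$, twisted by a continuous finite dimensional unitary representation $\chi$ of $K_f$. Let $f_t$ be the function on $G$ given by the trace of the kernel of $De^{-tD^2}$. We put
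\[
\Theta(t)=\int_X\tr\big(\Dd e^{-t\Dd^2}\big)(x,x)\,dx
=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}\tr\chi(\gamma)\,f_t(x^{-1}\gamma x)\,dx ,
\]
\[
\eta_{\Dd}(z)=\frac1{\Gamma(\frac{z+1}2)}\int_0^\infty t^{\frac{z-1}2}\Theta(t)\,dt .
\]

\begin{thm}\label{t:pole}
The integral defining $\Theta(t)$ converges absolutely. We have $\Theta(t)=O(e^{-c/t})$ as $t\to0$ for some $c>0$, and $\Theta(t)\sim\sum_{k\ge3}a_kt^{-k/2}$ as $t\to\infty$. Hence $\eta_{\Dd}(z)$ is holomorphic for $\Re z<2$ and extends meromorphically to $\C$, with at most simple poles at $z=2,3,4,\dots$. If $\rk G-\rk K\ne1$, then $f_t=0$.
\end{thm}

We can therefore define the eta invariant $\eta(\Dd)=\eta_{\Dd}(0)$. Divide $\bG(\Q)$ into classes $\fo$, two elements being in the same class if their semisimple parts are conjugate in $\bG(\Q)$. The elements of $\fo$ have a common translation length $l(\fo)=\inf_x d(x,\gamma x)$ on $G/K$. Let $\Theta_\fo(t)$ be the part of $\Theta(t)$ coming from $\gamma\in\Gamma\cap\fo$. In analogy with the delocalized invariants of Lott \cite{Lo}, put $\eta_\fo=\pi^{-1/2}\int_0^\infty t^{-1/2}\Theta_\fo(t)\,dt$. We define the zeta function of odd type by
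\[
Z(s)=\exp\Big(\pi i\sum_{l(\fo)>0}\eta_\fo\,e^{-sl(\fo)}\Big).
\]
If $\fo$ meets no proper rational parabolic subgroup, its closed geodesics form compact families. Then $\Theta_\fo$ unfolds to the orbital integrals computed in \cite{MS}, and $\eta_\fo$ is the same characteristic number as in the compact case. Thus $Z$ is the zeta function of Moscovici and Stanton when $X$ is compact. In the setting of \cite{Pa}, $\Theta$ is the relative trace and $Z$ is the Selberg zeta function of odd type, with its center moved to $0$.

\begin{thm}\label{t:eta}
We have $\Theta_\fo=0$ whenever $l(\fo)=0$. The series $\log Z(s)$ converges absolutely for $\Re s\gg0$, extends holomorphically to $\Re s>0$, and has a limit $\log Z(0)$ as $s\downarrow0$. Moreover
\[
\eta(\Dd)=\frac1{\pi i}\log Z(0).
\]
There is a factorization $Z=Z_HZ_C$, in which both factors have the same analytic properties as $Z$ and
\[
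\log Z_H(s)=-\sum_\fo n(\fo)\frac{e^{-sl(\fo)}}{l(\fo)},\qquad
\log Z_C(s)=-\sum_j\sum_\fo n_j(\fo)\Phi_j(l(\fo))\frac{e^{-sl(\fo)}}{l(\fo)} .
\]
The coefficients $n(\fo)$, given in \eqref{e:n}, come from unweighted orbital integrals. The index $j$ runs over a finite set. The $n_j(\fo)$ are the coefficients of a function $Z_{H,j}$ of the same kind as $Z_H$, attached to a proper rational Levi subgroup $\bM_j$, and $\Phi_j$ is the explicit integral \eqref{e:Phi}. If $\bM_j$ is maximal, the $j$-th factor of $Z_C(s)$ is
\[
\big(Z_{H,j}(s+\beta_j)/Z_{H,j}(s+b_j)\big)^{1/2}\qquad\text{with constants }0\le\beta_j<b_j .
\]
\end{thm}

In rank one Park found that the cusps cause no defect in Millson's formula. One would like this to hold in general. The next theorem shows that it holds for large classes of spaces, including spaces of any rational rank, but not for all.

\begin{thm}\label{t:cusp}
\emph{(1)} We have $Z_C=1$, and so $\eta(\Dd)=\frac1{\pi i}\log Z_H(0)$, in each of the following cases:
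\begin{itemize}
\item[(a)] $\bG$ is the restriction of scalars of an absolutely almost simple group over a number field with at least three archimedean places;
\item[(b)] $G$ has real rank one;
\item[(c)] $\bG=\mathrm{SL}_3$ and $K_f$ lies in a principal congruence subgroup of level $N\ge3$.
\end{itemize}
\emph{(2)} Let $\mathbb F$ be a cubic field with one real place, and let $\Gamma\subset \mathrm{SL}_2(\mathbb F)$ be the principal congruence subgroup of level $N\ge3$. There are Dirac operators on $\Gamma\bs(\mathbb H^3\times\mathbb H^2)$ for which $Z_H$ involves only compact families of closed geodesics and $e^{\pi i\eta(\Dd)}\ne Z_H(0)$. The defect is given by \eqref{e:defect}.
\end{thm}

We should say what is not proved here. We do not continue $Z$ across the imaginary axis, so the functional equation of \cite{Pa} is not extended, and we do not discuss determinants. Lattices which are not congruence subgroups are not covered. For a noncompact family of geodesics, $n(\fo)$ contains Arthur's global coefficients, for which we give no closed formula.

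Several of our tools have predecessors. The form of the Dirac operator along a parabolic subgroup is familiar from index theory on these spaces \cite{BM}, \cite{St}, \cite{HST}. Our computation of weighted orbital integrals is a transgression in the spirit of \cite{St}, and we use descent as Arthur does in \cite{A89}.

The paper is organized as follows. Section \ref{s2} computes the constant terms of the odd kernel. Section \ref{s3} recalls the trace formula. Section \ref{s4} evaluates the weighted orbital integrals, and Section \ref{s5} assembles the geometric side. Theorems \ref{t:pole}, \ref{t:eta} and \ref{t:cusp} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}.

\section{Dirac operators and their constant terms}\label{s2}

Our proofs use induction over Levi subgroups. Until Section \ref{s8}, $\bG$ is therefore the group of the introduction or one of its rational Levi subgroups, and $G=\bG(\R)^1$ is the subgroup on which all rational characters have absolute value one. It may be disconnected and may have noncompact center. We choose $K$ so that the Cartan involution $\theta$ acts by inversion on a fixed maximal $\Q$-split torus. All rational Levi subgroups $\bM$ are assumed to contain this torus. We put $M=\bM(\R)^1$, and let $\fa_\bM\subset\fp$ be the intersection of $\mathfrak g$ with the Lie algebra of the $\Q$-split center of $\bM$. It is orthogonal to the Lie algebra of $M$, because the Killing form is rational.

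A \emph{real Levi subgroup} is the centralizer $L\subset G$ of an abelian subspace of $\fp$. We write $L=L^1\times\exp\fa_L$, where $\fa_L$ is the part of its center in $\fp$. We put $K_L=K\cap L$, and $\fp_L$ is the intersection of $\fp$ with the Lie algebra of $L^1$. For subspaces, $\ominus$ denotes the orthogonal complement.

A Clifford module $E$ for $L^1$ is \emph{graded} if it has a self-adjoint involution $\omega$ which commutes with $\tau$ and anticommutes with $c$. We then put $\ch_E(k)=\tr(\omega\tau(k))$. If $V$ is a Clifford module for $G$ and $H$ is a unit vector spanning $\fa_L$, we write $V_H$ for $V$ regarded as a module for $L^1$ with grading $-ic(H)$. A \emph{virtual} module is a finite real linear combination of modules, and all our constructions extend linearly to these. Parthasarathy's formula \cite{Par} says that $D^2=-\Omega+C_V$, where $\Omega$ is the Casimir operator and $C_V$ commutes with $\tau$ and $c$. So $V$ is a direct sum of modules on which $C_V$ is scalar.

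The kernel $\Kk$ of an invariant operator is defined by writing the operator as $\Phi\mapsto\int_G\Kk(g)\Phi(\,\cdot\,g)\,dg$, with $\Kk(k_1gk_2)=\tau(k_1)\Kk(g)\tau(k_2)$. Let $\PW$ be the space of functions $\phi(\xi)$ for which $\phi(\lambda^2)$ is the Fourier transform of a function in $C_c^\infty(\R)$. It is stable under differentiation, under $\xi\mapsto y\xi+\xi_0$ with $y>0$, and under division by $\xi$ when $\phi(0)=0$. For $\phi\in\PW$, or $\phi(\xi)=e^{-t\xi}$ with $\Re t>0$, we put
\[
f_\phi=\tr\big(\text{kernel of }D\phi(D^2)\big),\qquad h^E_\phi=\tr\big(\omega\cdot\text{kernel of }\phi(D^2)\big),
\]
the second for a graded module $E$. These functions are invariant under conjugation by the maximal compact subgroup. They have compact support if $\phi\in\PW$, by finite propagation speed. The estimates of \cite{CGT} and exponential volume growth give, for the kernel $\Kk$ of a function $g(D)$ and a left invariant differential operator $\mathsf X$,
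\begin{equation}\label{e:L1}
\|\mathsf X\Kk\|_{L^1(G)}\le C\sum_{m\le m_0}\int_\R e^{c|u|}|\hat g^{(m)}(u)|\,du .
\end{equation}

\begin{prop}\label{p:odd}
We have $f_\phi\circ\theta=-f_\phi$. If $G$ is connected and $\rk G-\rk K\neq1$, then $f_\phi=0$.
\end{prop}

\begin{proof}
The map $\Phi\mapsto\Phi\circ\theta$ anticommutes with $D$, which gives the first claim. Next we note that, for any $G$,
\begin{equation}\label{e:fix}
\tr(c(Z)\tau(k))=0\quad\text{for all }Z\in\fp,\quad\text{unless }\dim\fp^k=1 ,
\end{equation}
where $\fp^k$ is the fixed space of $k\in K$. Indeed, by averaging we may take $Z\in\fp^k$, and then we conjugate by $c(Z')$ with $0\ne Z'\in\fp^k$ orthogonal to $Z$. If $G$ is connected, then $\dim\fp^k-(\rk G-\rk K)$ is even and nonnegative. So \eqref{e:fix} applies to all $k$ under our hypothesis. Taking $C_V$ scalar, we get for every irreducible unitary representation $\pi$
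\[
\pi(f_\phi)=\phi(C_V-\pi(\Omega))\sum_i\pi(X_i)\int_K\tr(c(X_i)\tau(k))\,\pi(k)\,dk=0 .\qedhere
\]
\end{proof}

Let $Q=LU$ be a real parabolic subgroup, with modular character $\delta_Q$. The constant term of a function $\Kk$ is $\Kk_Q(m)=\delta_Q(m)^{1/2}\int_U\Kk(mu)\,du$. We identify left $U$-invariant sections on $G/K$ with sections on $L/K_L$ by restriction and division by $\delta_Q^{1/2}$. If $\Kk$ is the kernel of an operator, then $\Kk_Q$ is the kernel of its action on these sections.

\begin{lem}\label{l:B}
On left $U$-invariant sections $D$ acts as $D_L+B_Q$, where $D_L$ is the Dirac operator of $L$ and $B_Q$ is a self-adjoint endomorphism of $V$. It commutes with $K_L$, it anticommutes with $c(\fp_L\oplus\fa_L)$ and with any grading of $V$, and $B_{\bar Q}=-B_Q$ for the opposite parabolic $\bar Q$.
\end{lem}

\begin{proof}
Let $\{E_\alpha\}$ be an orthonormal basis of $\mathfrak u$ consisting of root vectors. Put $X_\alpha=(E_\alpha-\theta E_\alpha)/\sqrt2$ and $Y_\alpha=(E_\alpha+\theta E_\alpha)/\sqrt2$. Since $X_\alpha=\sqrt2E_\alpha-Y_\alpha$, at points of $L$ the derivative $X_\alpha$ acts on our sections by $\tau(Y_\alpha)$. Hence
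\begin{equation}\label{e:B}
B_Q=c(\rho_Q)+\sum_\alpha c(X_\alpha)\tau(Y_\alpha),
\end{equation}
where $\rho_Q\in\fa_L$ is the half sum of the roots. For $Z\in\fp_L\oplus\fa_L$ we have $[Z,Y_\alpha]=\sum z_{\alpha\beta}X_\beta$, with $(z_{\alpha\beta})$ symmetric of trace $2\langle\rho_Q,Z\rangle$. So the anticommutator of $B_Q$ and $c(Z)$ is
\[
-2\langle\rho_Q,Z\rangle-\sum z_{\alpha\beta}c(X_\alpha)c(X_\beta)=0 .
\]
The same trace gives $\sum[Y_\alpha,X_\alpha]=2\rho_Q$, whence $B_Q^*=B_Q$. Passing to $\bar Q$ changes the signs of $\rho_Q$ and $X_\alpha$ and fixes $Y_\alpha$. The other claims are clear from \eqref{e:B}.
\end{proof}

\begin{prop}\label{p:const}
If $\dim\fa_L\ge2$, then $(f_\phi)_Q=0$. If $\fa_L$ is spanned by a unit vector $H$, and $E=\ker B_Q$ is graded by $-ic(H)$, then
\begin{equation}\label{e:const}
(f_\phi)_Q(me^{uH})=\int_\R\nu e^{i\nu u}\,h^E_{\phi(\nu^2+\,\cdot\,)}(m)\,\frac{d\nu}{2\pi},\qquad m\in L^1 ,
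\end{equation}
and $\ch_E=\ch_{V_H}$. In particular $(f_\phi)_\bP$ vanishes on $M$ for every proper rational parabolic subgroup $\bP=\bM\mathbf N$.
\end{prop}

\begin{proof}
By uniqueness for the wave equation, $(f_\phi)_Q$ is the trace of the kernel of $\lambda\phi(\lambda^2)$ evaluated at $D_L+B_Q$. Under the Fourier transform along $\fa_L$ this operator becomes $D_\nu=D_{L^1}+B_Q+ic(\nu)$, and
\[
(f_\phi)_Q(me^a)=\int_{\fa_L}e^{-i\langle\nu,a\rangle}\tr\big(\text{kernel of }D_\nu\phi(D_\nu^2)\big)(m)\,\frac{d\nu}{(2\pi)^{\dim\fa_L}} .
\]
The three summands of $D_\nu$ anticommute. If $\dim\fa_L\geq2$, choose a unit vector $H'\in\fa_L$ orthogonal to $\nu$. Then $c(H')$ anticommutes with $D_\nu$, so the trace is zero. If $\fa_L=\R H$, conjugation by $c(H)$ shows that only the summand $ic(\nu H)=-\nu\omega$ contributes, where $\omega=-ic(H)$. The endomorphism $B_Q$ is odd, commutes with $D_\nu^2$ and $K_L$, and is invertible on $E^\perp$. So $E^\perp$ contributes neither to the supertrace of the kernel nor to $\ch_{V_H}$. This gives \eqref{e:const}, whose right side vanishes at $u=0$.
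\end{proof}

We shall need one identity for a graded module $E$ of $L^1$. Let $\tilde\phi\in\PW$ and let $\Kk$ be the kernel of $D\tilde\phi(D^2)$. The kernel of $D^2\tilde\phi(D^2)$ equals both $\sum c(X_i)\frac d{ds}\Kk(e^{-sX_i}g)$ and $-\sum\frac d{ds}\Kk(ge^{sX_i})c(X_i)$ at $s=0$. Averaging the two supertraces gives
\begin{equation}\label{e:div}
h^E_{\xi\tilde\phi}(g)=\frac12\sum_i\frac d{ds}\Big|_{s=0}\tr\big(\omega\,c(X_i)\Kk(e^{-sX_i}ge^{sX_i})\big).
\end{equation}

\begin{lem}\label{l:ind}
For $\gamma\in L^1$ and $\phi\in\PW$, the orbital integral of $h^E_\phi$ at $\gamma$ equals $\phi(0)I_E(\gamma)$, where $I_E(\gamma)$ is independent of $\phi$ and depends only on $\ch_E$, linearly.
\end{lem}

\begin{proof}
An invariant distribution annihilates \eqref{e:div}, which proves the first assertion. If $C_E=C$ is scalar, the supertrace of the kernel of $\phi(-\Omega)$ has orbital integral $\phi(-C)I_E(\gamma)$. This supertrace depends linearly on $\ch_E$ alone. Given finitely many modules, choose $\phi$ equal to $1$ at all the points $-C$ which occur.
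\end{proof}

\section{The Arthur trace formula}\label{s3}

Let $\Ff\in C_c^\infty(\bG(\A_f))$ be supported on \emph{compact elements}, that is, on elements which lie in a compact subgroup. Its constant terms $\Ff_\bP$ have the same property. For $F=f_t\otimes\Ff$ we put
\[
\Theta_\fo(t)=\int_{\bG(\Q)\bs\bG(\A)^1}\sum_{\gamma\in\fo}F(x^{-1}\gamma x)\,dx,\qquad\Theta(t)=\sum_\fo\Theta_\fo(t).
\]
By strong approximation these are the functions of the introduction if $\Ff$ is $\vol(K_f)^{-1}\tr\chi$ on $K_f$ and zero elsewhere. We use the following four results, with the normalizations of \cite{A05}. Let $\mathcal C$ be the space of functions on $\bG(\A)^1$ of a fixed level all of whose derivatives are integrable. It contains $F$ by \eqref{e:L1}.

\smallskip
\noindent(A) \emph{Truncation.} Arthur's distribution $J_\fo(F)$ is a value of the polynomial in $T$ obtained by integrating a truncated kernel $k^T_\fo(x)$. This kernel is $\sum_{\gamma\in\fo}F(x^{-1}\gamma x)$ plus a combination of truncated translates of
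\[
K_{\bP,\fo}(x)=\sum_{\gamma\in\bM(\Q)\cap\fo}\int_{\mathbf N(\A)}F(x^{-1}\gamma nx)\,dn,\qquad\bP=\bM\mathbf N\ne\bG
\]
\cite[\S\S6, 9, 10]{A05}. For sufficiently regular $T$, the sum $\sum_\fo\int|k_\fo^T(x)|\,dx$ is bounded by a continuous seminorm on $\mathcal C$ \cite[Theorems 3.1 and 5.1]{FL}.

\smallskip
\noindent(B) \emph{Fine geometric expansion} \cite[Theorem 19.2]{A05}. For each $\fo$, each sufficiently large finite set $S$ of places, and $F$ of compact support,
\[
J_\fo(F)=\sum_\bM\frac{|W_0^\bM|}{|W_0^\bG|}\sum_{\gamma\in(\bM(\Q)\cap\fo)_{\bM,S}}a^\bM(S,\gamma)J_\bM(\gamma,F).
\]
The sums are finite, $W_0^\bM$ is the rational Weyl group, and the coefficient $a^\bM(S,\gamma)$ does not depend on $\bG$. The distribution $J_\bM(\gamma,\cdot)$ is a measure carried by elements whose semisimple part is conjugate to that of $\gamma$ \cite[Corollary 6.2]{A88}. It splits as
\begin{equation}\label{e:split}
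J_\bM(\gamma,f\otimes\Ff)=\sum_{\bL_1,\bL_2\supset\bM}d(\bL_1,\bL_2)\,J^{\bL_1}_\bM(\gamma,f_{\bP_1})\,J_\bM^{\bL_2}(\gamma,\Ff_{\bP_2}),
\end{equation}
where $\bP_i$ has Levi factor $\bL_i$, and $d(\bG,\bL_2)$ is $1$ for $\bL_2=\bM$ and $0$ otherwise \cite[\S18]{A05}.

\smallskip
\noindent(C) \emph{Real weighted orbital integrals} \cite[\S18]{A05}. Let $R$ be a real Levi subgroup. Consider the polytope in $\fa_R$ spanned by the points $-H_P(x)$, where $P$ runs over the real parabolic subgroups with Levi factor $R$ and $H_P$ is the Iwasawa projection. Its faces correspond to the parabolic subgroups $Q\supset R$. Let $v_R(x)$ and $v_R^Q(x)$ be the volumes of the polytope and of these faces. Suppose that the semisimple part of $\gamma\in R$ has centralizer in $R$. Then $J_R^G(\gamma,f)$ is the normalized orbital integral of $f$ with the weight $v_R$. If $f$ is invariant under conjugation by $K$, the weight $v_R^Q$ gives $J_R^L(\gamma,f_Q)$, where $L$ is the Levi factor of $Q$.

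If $R\subset\bM(\R)$, then $J_\bM(\gamma,f)$ is the orbital integral with weight $v_\bM$, the volume of the projection of the polytope to $\fa_\bM$. This weight is a linear combination of the $v_R^Q$ with $\dim\fa_L=\dim\fa_R-\dim\fa_\bM$ \cite[Proposition 7.1]{A88b}. For arbitrary $\gamma\in\bM(\R)$,
\begin{equation}\label{e:limit}
J_\bM(\gamma,f)=\lim_{a\to0}\sum_{\bL\supset\bM}r_\bM^\bL(\gamma,e^a)J_\bL(e^a\gamma,f),
\end{equation}
where $a\in\fa_\bM$ is generic and $r_\bM^\bM=1$. The functions $r_\bM^\bL$ are defined canonically from the real group, the subspace $\fa_\bM$, the metric and $\gamma$.

\smallskip
\noindent(D) \emph{Spectral side} \cite[Corollary 1]{FLM}, together with \cite{FL}. For $F\in\mathcal C$, the sum $\sum_\fo J_\fo(F)$ is a finite sum of terms
\begin{equation}\label{e:spec}
\int_{\fa_\bL}\tr\big(A(\nu)\rho(\bP,i\nu,F)\big)\,d\nu ,
\end{equation}
which converge absolutely in the trace norm. Here $\bP=\bM\mathbf N$ may equal $\bG$, $\bL\supset\bM$, and $\rho(\bP,i\nu)$ is induced from the discrete spectrum of $\bM$. The operator $A(\nu)$ is a product of intertwining operators and their derivatives. It commutes with the maximal compact subgroup of $\bG(\A)$ and is real analytic in $\nu$ on each automorphic form.

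\begin{prop}\label{p:int}
For $F=f_t\otimes\Ff$ with $\Re t>0$ we have
\[
\sum_\fo\int\Big|\sum_{\gamma\in\fo}F(x^{-1}\gamma x)\Big|\,dx<\infty,\qquad\Theta_\fo(t)=J_\fo(F).
\]
Moreover $\sum_\fo|\Theta_\fo(t)|\le Ce^{ct}$ for real $t\ge1$.
\end{prop}

\begin{proof}
Consider a term of $K_{\bP,\fo}(x)$. If its factor at the finite places is not zero, then $\gamma$ is a compact element of $\bM(\A_f)$. The product formula then gives $\gamma\in M$. The real factor is a multiple of the value of $(f_t)_\bP$ at an $\bM(\R)$-conjugate of $\gamma$, and this is zero by Proposition \ref{p:const}. So the truncation has no effect, and the claims follow from (A) and \eqref{e:L1}.
\end{proof}

\section{Unipotent terms and weighted orbital integrals}\label{s4}

In this section $\phi\in\PW$. After conjugation in $M$, an element $\gamma\in M$ has the Jordan decomposition
\[
\gamma=e^Y\gamma',\qquad\gamma'=\sigma u,
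\]
with commuting factors, where $Y\in\fp$, $\sigma\in K$ and $u$ is unipotent. Its translation length is $l(\gamma)=|Y|$. We begin with the elements of length zero.

\begin{prop}\label{p:unip}
If $\theta\gamma$ is conjugate to $\gamma$ in $M$, then $J_\bM(\gamma,f_\phi)=0$. This is the case whenever $l(\gamma)=0$.
\end{prop}

\begin{proof}
The automorphism $\theta$ preserves $K$, $\bM(\R)$, $\fa_\bM$ and the metric. By transport of structure, $J_\bM(\gamma,f\circ\theta)=J_\bM(\theta\gamma,f)$. Under the hypothesis this is $J_\bM(\gamma,f)$; the invariant measure on the class is preserved because $\theta$ is an involution. Now use $f_\phi\circ\theta=-f_\phi$.

Let $\gamma=\sigma u$. The centralizer $M_\sigma$ is reductive and stable under $\theta$, and $\theta\sigma=\sigma$. If $u\neq1$, then after conjugation in $M_\sigma$ we have $u=\exp e_+$, where $(e_+,e_0,e_-)$ is an $\mathfrak{sl}_2$-triple with $\theta e_+=-e_-$ \cite[Theorem 9.4.1]{CM}. The elements $e_+$ and $-e_-$ are conjugate under $\mathrm{SL}_2(\R)$.
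\end{proof}

Next we compute the weighted orbital integrals of the supertraces $h^E_\phi$. Put $\Sigma_r=\{1>y_1>\dots>y_r>0\}$. Let $R\subset L$ be real Levi subgroups with $\dim\fa_R-\dim\fa_L=r$. A \emph{flag} is a chain $L=L_0\supset L_1\supset\dots\supset L_r=R$ of distinct real Levi subgroups. It determines, up to sign, unit vectors $n_k$ spanning $\fa_{L_k}\ominus\fa_{L_{k-1}}$.

\begin{prop}\label{p:trans}
Let $E$ be a graded module for $L^1$. There is a finite set of triples, each consisting of a flag, a vector $b\in(0,\infty)^r$ and a graded module $E'$ for $R^1$, with the following property. Suppose that $a\in\fa_R\ominus\fa_L$ has centralizer $R$ in $L$, and that $\gamma'\in R^1$ has length zero. Then
\begin{multline}\label{e:trans}
J_R^{L}(e^a\gamma',h^E_\phi)=\sum(-1)^rb_1\cdots b_r\,I_{E'}(\gamma')\\
\times\int_{\Sigma_r}\int_{\R^r}e^{i\sum_k\nu_k\langle a,n_k\rangle}\,\phi^{(r)}\Big(\sum_ky_k(\nu_k^2+b_k^2)\Big)\frac{d\nu}{(2\pi)^r}\,dy .
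\end{multline}
Reversing the grading of $E$ reverses the grading of each $E'$.
\end{prop}

\begin{proof}
For $r=0$ this is Lemma \ref{l:ind}. Let $r\ge1$ and $\gamma=e^a\gamma'$. We work in $L^1$.

The facets of the polytope correspond to the maximal parabolic subgroups $Q=L_1U$ containing $R\cap L^1$. The outer unit normal $n_Q$ of such a facet spans the positive chamber of $Q$, and the facet lies at height $-\langle n_Q,H_Q(x)\rangle$. The derivative of the volume of a polytope is the sum of the volumes of its facets times the derivatives of their heights. Writing $x\in Q\,k_Q(x)$ with $k_Q(x)\in K_L$, we get
\[
\frac d{ds}\Big|_{s=0}v_R(xe^{sZ})=-\sum_Qv_R^Q(x)\,\langle n_Q,\mathrm{Ad}(k_Q(x))Z\rangle,\qquad Z\in\fp_L .
\]
We insert \eqref{e:div} in the weighted orbital integral and move the derivatives onto $v_R$, using the invariance of the measure. This is legitimate because $v_R$ is smooth and left $R$-invariant, and the integrand has compact support modulo $R$. The equivariance of $\Kk$ removes $k_Q(x)$, and we obtain
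\[
J_R^L(\gamma,h^E_{\xi\tilde\phi})=\frac12\sum_QJ_R^{L_1}\big(\gamma,\tr(\omega\,c(n_Q)\Kk_Q)\big).
\]
By Lemma \ref{l:B}, $\Kk_Q$ is the kernel of $(D_{L_1}+B_Q)\tilde\phi(D_{L_1}^2+B_Q^2)$. Both $n_Q$ and $B_Q$ change sign when $Q$ is replaced by $\bar Q$. Hence the terms with the factor $D_{L_1}$ cancel in pairs, and the terms with $B_Q$ add up.

Put $\beta=-\omega c(n_Q)B_Q$, which depends only on $L_1$. The three factors anticommute with each other and with $c(\fp_{L_1})$. So $\beta$ is self-adjoint, $\beta^2=B_Q^2$, and $\beta$ commutes with $K_{L_1}$ and anticommutes with $c(\fp_{L_1})$. For $b>0$ the space $E_b=\ker(B_Q^2-b^2)$, with the grading $\beta/b$, is thus a graded module for $L_1^1$. Let $\gamma_1$ be the component of $\gamma$ in $L_1^1$. The Fourier transform along $n_1=n_Q$ gives
\begin{equation}\label{e:step}
J_R^L(\gamma,h^E_{\xi\tilde\phi})=-\sum_{L_1}\sum_{b>0}b\int_\R e^{i\nu\langle a,n_1\rangle}J_R^{L_1}\big(\gamma_1,h^{E_b}_{\tilde\phi(\nu^2+b^2+\,\cdot\,)}\big)\frac{d\nu}{2\pi}.
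\end{equation}

Now take $\tilde\phi(\xi)=\phi'(y_1\xi)$. The left side of \eqref{e:step} is then the derivative in $y_1$ of $J_R^L(\gamma,h^E_{\phi(y_1\,\cdot)})$. This last function vanishes for small $y_1$, because the kernel is supported within distance $O(\sqrt{y_1})$ of $K_L$, while $l(\gamma)=|a|>0$. We integrate over $0<y_1<1$, apply the induction hypothesis to $L_1$, and rescale the inner variables $y_k$ by $y_1$. This gives \eqref{e:trans}. The integral converges absolutely, since its inner part is $O((y_1\cdots y_r)^{-1/2})$. The last assertion holds because $\beta$ is linear in $\omega$.
\end{proof}

The modules $E'$ belong to real Levi subgroups. For the induction we have to express them by Dirac operators on rational ones. The next lemma, a form of Dirac induction, does this.

\begin{lem}\label{l:ext}
Let $H\in\fp$ be a unit vector whose centralizer $R$ has $\fa_R=\R H$, and let $E$ be a graded module for $R^1$. There is a virtual Clifford module $V$ for $G$ with the following property. For every unit vector $H'$ whose centralizer $R'$ has $\fa_{R'}=\R H'$, and every $k\in K_{R'}$,
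\begin{equation}\label{e:ext}
\ch_{V_{H'}}(k)=\sum_{\substack{x\in K/K_R\\ \mathrm{Ad}(x)H=\pm H'}}\pm\ch_E(x^{-1}kx).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\dim\fp^k\ge2$. The left side is zero for every $V$, by \eqref{e:fix}. If $k$ fixes a nonzero vector of $\fp_{R'}$, each term on the right vanishes, since Clifford multiplication gives an odd automorphism of $E$ commuting with $x^{-1}kx$. Otherwise $\R H'$ is maximal abelian in $\fp^k$. The centralizer of $k$ in $K$ is then transitive on the unit sphere of $\fp^k$, so one of its elements takes $H'$ to $-H'$. This element cancels the terms on the right in pairs. It remains to consider those $k$ with $\fp^k=\R H'$.

Let $\mathbb S$ be an irreducible module of the Clifford algebra of $\fp$. Let $K'\subset K$ be the stabilizer of its isomorphism class. It has index at most two and contains every $k$ with $\dim\fp^k=1$. A central extension $\tilde K$ of $K'$ by $U(1)$ acts on $\mathbb S$. Consider the orbit $\mathcal O=\mathrm{Ad}(K)H$, for which
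\[
\fp=\R H\oplus\fp_R\oplus T_H\mathcal O .
\]
Let $\mathcal F_H$ be the graded space of linear maps $\mathbb S_H\to E$ which supercommute with $c(\fp_R)$. Transporting $E$ by $K$, we get a graded $\tilde K$-bundle $\mathcal F$ on $\mathcal O$. Composition with $c(Z)$, $Z\in T\mathcal O$, is an odd elliptic symbol on $\mathcal F$. Its index $W$ is a virtual representation of $\tilde K$, and $\mathbb S\otimes W$ is a virtual Clifford module for $K'$.

Since a Clifford algebra is graded central simple, $\mathrm{Hom}(\mathbb S_H,E)\cong\Lambda\fp_R\otimes\mathcal F_H$ as graded representations of the stabilizer of $H$. Similarly $\mathrm{End}\,\mathbb S_H$ is the sum of $e_0$ copies of $\Lambda(H^\perp)$, with $e_0=1$ or $2$ according as $\dim\fp$ is odd or even. So for a lift $\tilde k$ of an element $k$ with $\fp^k=\R H$,
\[
\ch_{\mathcal F_H}(\tilde k)=\frac{\ch_E(k)\,\overline{\ch_{\mathbb S_H}(\tilde k)}}{\det(1-k|\fp_R)},\qquad
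|\ch_{\mathbb S_H}(\tilde k)|^2=e_0\det(1-k|H^\perp)\neq0 .
\]
If $\fp^k=\R H'$, the fixed points of $k$ on $\mathcal O$ are the points of $\mathcal O\cap\{\pm H'\}$, and they are nondegenerate. The Atiyah--Bott formula \cite{AB} therefore gives
\[
\tr(\tilde k|W)=e_0\sum_{\mathrm{Ad}(x)H=\pm H'}\frac{\ch_E(x^{-1}kx)}{\pm\ch_{\mathbb S_{H'}}(\tilde k)} .
\]
Thus $\mathbb S\otimes W$ satisfies \eqref{e:ext} up to the factor $e_0$. We induce it to $K$ and divide by $e_0[K:K']$.
\end{proof}

For a Clifford module $V$ of $G$ and $\gamma=e^{lH}\gamma'\in G$ with $|H|=1$, we define
\[
\ind_V(\gamma)=I_{V_H}(\gamma')
\]
if $l>0$ and the centralizer $R$ of $H$ has $\fa_R=\R H$. In all other cases we put $\ind_V(\gamma)=0$. The same definition applies to $M$. For a unit vector $\kappa=(\kappa_0,\dots,\kappa_r)$ with $\kappa_0>0$, and for $b\in(0,\infty)^r$, let
\begin{multline}\label{e:Psi}
\Psi_{\kappa,b}(l,\phi)=(-1)^r\kappa_0\,b_1\cdots b_r\\
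\times\int_{\Sigma_r}\int_{\R^{r+1}}\nu_0\,e^{il\langle\kappa,\nu\rangle}\phi^{(r)}\Big(\nu_0^2+\sum_{k=1}^ry_k(\nu_k^2+b_k^2)\Big)\frac{d\nu}{(2\pi)^{r+1}}\,dy .
\end{multline}

\begin{thm}\label{t:weighted}
Let $r=\dim\fa_\bM$. There is a finite set of triples $j=(V_j,\kappa,b)$, with $V_j$ a virtual Clifford module for $M$, such that for all $\gamma\in M$ and $\phi\in\PW$
\[
J_\bM(\gamma,f_\phi)=\sum_j\ind_{V_j}(\gamma)\,\Psi_{\kappa,b}(l(\gamma),\phi).
\]
For $\bM=\bG$ there is one triple, with $V_j=V$. The left side vanishes unless $Y\ne0$ and the centralizer $R$ of $\fa_\bM+\R Y$ satisfies $\dim\fa_R=r+1$.
\end{thm}

\begin{proof}
By Proposition \ref{p:unip} we may assume $Y=lH$ with $l>0$ and $|H|=1$. For generic $a\in\fa_\bM$ the centralizer of $Y+a$ is $R$. By (C), each term $J_\bL(e^a\gamma,f_\phi)$ in \eqref{e:limit} is a combination of integrals of constant terms $(f_\phi)_Q$, where the Levi factor $L$ of $Q$ has $\dim\fa_L=\dim\fa_R-\dim\fa_\bL$. As $\fa_R\supset\fa_\bM\oplus\R H$, Proposition \ref{p:const} shows that they all vanish unless $\bL=\bM$ and $\fa_R=\fa_\bM\oplus\R H$.

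Assume the latter equality. Then $v_\bM$ is the volume of the projection of a polytope along $H$. Summing over the facets which face $H$, we get
\[
v_\bM=\sum_{\langle n_Q,H\rangle>0}\langle n_Q,H\rangle\,v_R^Q ,
\]
where $Q\supset R$ has $\fa_L=\R n_Q$ and $n_Q$ is the outer unit normal. (If $G$ has noncompact center, the only term is $Q=G$, with $n_Q=H$.) We apply \eqref{e:const} and then \eqref{e:trans}, and let $a\to0$ under the absolutely convergent integral. This gives
\begin{equation}\label{e:pre}
J_\bM(\gamma,f_\phi)=\sum I_{E'}(\gamma')\,\Psi_{\kappa,b}(l,\phi),\qquad\kappa_k=\langle H,n_k\rangle,\quad n_0=n_Q .
\end{equation}
The vectors $n_0,\dots,n_r$ form an orthonormal basis of $\fa_R$, so $|\kappa|=1$. For $\bM=\bG$ this proves the theorem, since $\ch_{\ker B_Q}=\ch_{V_H}$.

In general, only finitely many $K\cap M$-orbits of lines $\R H$ occur. Fix one such line. Replacing $H$ by $-H$ replaces each $Q$ by $\bar Q$, so it only reverses the gradings of the modules $E'$ in \eqref{e:pre}. Apply Lemma \ref{l:ext}, for the group $M$, to each $E'$, and call the result $V'$. By Lemma \ref{l:ind}, $\ind_{V'}$ vanishes on elements belonging to other orbits of lines. If $-H$ is not conjugate to $H$ under $K\cap M$, then $\ind_{V'}(e^{\pm lH}\gamma')=\pm I_{E'}(\gamma')$, and we take $V_j=V'$. If $\mathrm{Ad}(w)H=-H$ for some $w\in K\cap M$, then
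\[
\ind_{V'}(\gamma)=I_{E'}(\gamma')-I_{E'}(w^{-1}\gamma'w).
\]
In this case we average \eqref{e:pre} for the conjugate elements $\gamma$ and $w^{-1}\gamma w$, and take $V_j=\frac12V'$.
\end{proof}

\section{The odd heat trace and the geometric side}\label{s5}

We first evaluate \eqref{e:Psi} at $\phi(\xi)=e^{-t\xi}$. For $r=0$ the result is
\[
\psi_t(l)=\frac{2\pi i\,l}{(4\pi t)^{3/2}}\,e^{-l^2/4t}.
\]
For a triple $j$ with $r\ge1$, define a measure on $\{y_1>\dots>y_r>0\}$ and a time $T=T(t,y)$ by
\begin{equation}\label{e:m}
dm_j(y)=\prod_{k=1}^r\frac{b_ke^{-b_k^2y_k}}{\sqrt{4\pi y_k}}\,dy_k,\qquad
\frac1T=\frac{\kappa_0^2}t+\sum_{k=1}^r\frac{\kappa_k^2}{y_k}.
\end{equation}
The mass of $m_j$ is at most $2^{-r}$. Computing the Gaussian integrals in \eqref{e:Psi} and rescaling $y$ by $t$, we get the function
\begin{equation}\label{e:Psit}
\Psi_j(l,t)=\int_{y_1<t}\kappa_0^2\,(T/t)^{3/2}\,\psi_T(l)\,dm_j(y).
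\end{equation}
For real $t$ we have $T\le t$ in this integral, so $|\Psi_j(l,t)|\le|\psi_t(l)|$. For complex $t$ the formula holds with all $y_k$ on the ray through $t$. On each ray in the right half-plane $m_j$ has finite total variation.

For $l(\fo)>0$ we define
\begin{equation}\label{e:n}
n(\fo)=n^\bG(\fo;V,\Ff)=\sum_{\gamma\in(\fo)_{\bG,S}}a^\bG(S,\gamma)\,J_\bG(\gamma,\Ff)\,\ind_V(\gamma).
\end{equation}
From now on $j$ runs over the triples of Theorem \ref{t:weighted} for all proper $\bM=\bM_j$. We absorb the factor $|W_0^\bM|/|W_0^\bG|$ in $V_j$. Let $n_j(\fo)$ be the sum of the numbers $n^\bM(\fo';V_j,\Ff_\bP)$ over the finitely many classes $\fo'$ of $\bM$ contained in $\fo$.

\begin{prop}\label{p:geom}
If $l(\fo)=0$, then $\Theta_\fo=0$. If $l=l(\fo)>0$, then $n(\fo)$ does not depend on the large set $S$, and
\begin{equation}\label{e:geom}
\Theta_\fo(t)=n(\fo)\psi_t(l)+\sum_jn_j(\fo)\Psi_j(l,t),\qquad\Re t>0 .
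\end{equation}
The lengths of the classes which contribute are bounded below by some $l_0>0$, and $\sum_\fo|n(\fo)|e^{-sl(\fo)}<\infty$ for $s\gg0$.
\end{prop}

\begin{proof}
Let $\phi\in\PW$, and take $S$ so large that the semisimple elements in (B) are compact outside $S$. If a finite factor in \eqref{e:split} is not zero, the semisimple part of $\gamma$ is compact at every finite place, so $\gamma\in M$. By Proposition \ref{p:const}, only the term $\bL_1=\bG$ then survives:
\[
J_\bM(\gamma,f_\phi\otimes\Ff)=J_\bM(\gamma,f_\phi)\,J_\bM^\bM(\gamma,\Ff_\bP).
\]
Now (B) and Theorem \ref{t:weighted} give the asserted formulas with $\phi$ in place of $e^{-t\xi}$. We approximate $e^{-t\xi}$ by cutting off the Fourier transform of $e^{-t\lambda^2}$. By \eqref{e:L1} the functions $f_\phi\otimes\Ff$ converge in $\mathcal C$, and \eqref{e:Psi} is continuous on the Schwartz space of $[0,\infty)$. This proves \eqref{e:geom} and the vanishing for $l=0$. The independence of $S$ follows from \eqref{e:geom} by induction on $\dim\bG$.

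A contributing element is compact at all finite places. So its characteristic polynomial, in the adjoint representation of the original semisimple group, has integer coefficients. This polynomial determines $l$, and only finitely many such polynomials occur for $l\le1$. This gives $l_0$.

Finally, \eqref{e:geom}, Proposition \ref{p:int} and induction give $\sum|n(\fo)||\psi_t(l(\fo))|\le Ce^{ct}$ for $t\ge1$. Since $|\psi_t(l)|\ge C^{-1}t^{-3/2}e^{-t/4}$ for $l_0\le l\le t$, the sum of $|n(\fo)|$ over $l(\fo)\le t$ grows at most exponentially.
\end{proof}

Put $\Theta^H(t)=\sum_\fo n(\fo)\psi_t(l(\fo))$, and define $\Theta_j^H$ in the same way with $n_j$. Thus $\Theta^H_j$ is the function $\Theta^H$ of the data $(\bM_j,V_j,\Ff_\bP)$. On each ray in the right half-plane, Proposition \ref{p:geom} gives
\begin{equation}\label{e:bound}
\sum_\fo|n(\fo)\psi_t(l(\fo))|\le Ce^{C|t|-c/|t|},
\end{equation}
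and likewise for $n_j$. Summing \eqref{e:geom}, we obtain
\begin{equation}\label{e:sum}
\Theta(t)=\Theta^H(t)+\sum_j\int_{y_1<t}\kappa_0^2\,(T/t)^{3/2}\,\Theta_j^H(T)\,dm_j(y).
\end{equation}
In particular $\Theta(t)=O(e^{-c/|t|})$ as $t\to0$ along each ray.

\section{Meromorphic continuation of the eta function}\label{s6}

The behavior for large time comes from the spectral side.

\begin{prop}\label{p:large}
We have $\Theta(t)=O(|t|^{-1})$ as $t\to\infty$ along each ray in the right half-plane. On the real axis, $\Theta(t)\sim\sum_{k\ge3}a_kt^{-k/2}$.
\end{prop}

\begin{proof}
Consider one term \eqref{e:spec}. Let $\mathcal H$ be the space of $K$-invariant vectors, of the level of $\Ff$, in the tensor product of the induced representation with $V$. By Lemma \ref{l:B}, $D$ acts on $\mathcal H$ as $D_\nu=D_0+ic(\nu)$, and the two summands anticommute. So $D_\nu^2=D_0^2+|\nu|^2$. By M\"uller's trace class theorem \cite{Mu}, $D_0$ has discrete spectrum with finite multiplicities. The term \eqref{e:spec} equals
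\[
\int_{\fa_\bL}\tr_{\mathcal H}\big(A'(\nu)D_\nu e^{-tD_\nu^2}\big)\,d\nu,\qquad A'(\nu)=A(\nu)\rho(\bP,i\nu,\Ff).
\]
Applying (D) to the matrix entries of the kernel of $e^{-D^2}$ shows that the trace norm of $A'(\nu)e^{-D_\nu^2}$ is integrable in $\nu$.

Let $\Pi$ be the projection onto $\ker D_0$. It commutes with $D_\nu$, and $D_\nu^2$ is bounded below by a positive constant on the range of $1-\Pi$. So this range contributes $O(e^{-c\Re t})$. What remains is
\[
\int_{\fa_\bL}\tr\big(A'(\nu)\,ic(\nu)\,\Pi\big)\,e^{-t|\nu|^2}\,d\nu .
\]
This is zero if $\fa_\bL=0$. Otherwise the trace is smooth in $\nu$, because $\Pi$ has finite rank, and it vanishes at $\nu=0$. This gives the bound $O(|t|^{-1})$. For real $t$, Taylor expansion at $\nu=0$ gives an asymptotic series in the powers $t^{-m-\frac12\dim\fa_\bL}$ with $m\ge1$, since the terms of odd degree integrate to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pole}]
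The absolute convergence is Proposition \ref{p:int}, and the asymptotics are \eqref{e:sum} and Proposition \ref{p:large}. Hence $\int_0^1t^{(z-1)/2}\Theta(t)\,dt$ is entire. The integral over $[1,\infty)$ extends meromorphically, with principal parts $-2a_k/(z-k+1)$ for $k\ge3$. The last assertion is Proposition \ref{p:odd}, since $G$ is connected when $\bG$ is semisimple and simply connected.
\end{proof}

\section{Eta invariants and zeta functions of odd type}\label{s7}

Fix $y$ in \eqref{e:m}. As $t$ runs from $y_1$ to $\infty$, the time $T$ runs from $T_-$ to $T_+$, where
\[
\frac1{T_+}=\sum_{k=1}^r\frac{\kappa_k^2}{y_k},\qquad\frac1{T_-}=\frac1{T_+}+\frac{\kappa_0^2}{y_1}.
\]
Here $T_+=\infty$ is allowed. Moreover
\begin{equation}\label{e:change}
t^{-1/2}\,\kappa_0^2\,(T/t)^{3/2}\,dt=T^{-1/2}\,dT .
\end{equation}
This identity lets us pass from the boundary components to $X$.

\begin{prop}\label{p:L1}
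The function $t^{-1/2}\Theta^H(t)$ is absolutely integrable along every ray in the right half-plane.
\end{prop}

\begin{proof}
The function $t^{-1/2}\Theta(t)$ has this property, by Proposition \ref{p:large} and the bound following \eqref{e:sum}. By \eqref{e:change}, the $j$-th term of \eqref{e:sum} contributes at most the total variation of $m_j$ times $\int|T^{-1/2}\Theta_j^H(T)\,dT|$. This is finite by induction on $\dim\bG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eta}]
The first assertion is in Proposition \ref{p:geom}. For $0<U\le\infty$ and $s\ge0$ we have the elementary formula
\begin{equation}\label{e:erfc}
\frac1{\sqrt\pi}\int_0^UT^{-1/2}\erfc\big(s\sqrt{T_U}\big)\,\psi_T(l)\,dT=\frac i{\pi l}\,e^{-sl-l^2/4U},\qquad\frac1{T_U}=\frac1T-\frac1U .
\end{equation}
For $U=\infty$ it follows by differentiating in $s$, since $\int_0^\infty e^{-s^2T}\psi_T(l)\,dT=\frac i2e^{-sl}$. The general case follows by taking $T_U$ as the variable. From \eqref{e:geom}, \eqref{e:change} and \eqref{e:erfc} with $s=0$ we get
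\[
\eta_\fo=\frac i{\pi l}\Big(n(\fo)+\sum_jn_j(\fo)\Phi_j(l)\Big),\qquad l=l(\fo),
\]
where
\begin{equation}\label{e:Phi}
\Phi_j(l)=\int\big(e^{-l^2/4T_+}-e^{-l^2/4T_-}\big)\,dm_j(y).
\end{equation}
Since $0\le\Phi_j\le1$, this proves the absolute convergence of $\log Z(s)$ for $\Re s\gg0$ and the factorization $Z=Z_HZ_C$. If $\bM_j$ is maximal, then $r=1$ and
\begin{equation}\label{e:Phi1}
\Phi_j(l)=\tfrac12\big(e^{-b_1|\kappa_1|l}-e^{-b_1l}\big),\qquad|\kappa_1|<1 ,
\end{equation}
which gives the stated form of the $j$-th factor.

For the continuation, fix $|\alpha|<\pi/2$ and take all the variables $T$, $U$, $y_k$ on the ray $e^{i\alpha}\R_+$. By Cauchy's theorem, \eqref{e:Phi} remains true, and so does \eqref{e:erfc} for $s$ in the sector $\mathcal S_\alpha=\{|\arg s+\alpha/2|<\pi/4\}$. Put
\[
\mathcal E(s,U)=\frac1{\sqrt\pi}\int_0^UT^{-1/2}\erfc\big(s\sqrt{T_U}\big)\,\Theta^H(T)\,dT,
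\]
and define $\mathcal E_j$ in the same way with $\Theta_j^H$. The function $\erfc$ is bounded on $|\arg z|\le\pi/4$. By Proposition \ref{p:L1}, $\mathcal E$ and $\mathcal E_j$ are therefore holomorphic on $\mathcal S_\alpha$, continuous on its closure, and bounded uniformly in $U$. For large $s$ in a closed subsector, \eqref{e:bound} and $|T_U|\ge|T|$ allow us to integrate term by term. Then \eqref{e:erfc} gives
\begin{align*}
\frac1{\pi i}\log Z_H(s)&=\mathcal E(s,\infty),\\
\frac1{\pi i}\log Z_C(s)&=\sum_j\int\big(\mathcal E_j(s,T_+)-\mathcal E_j(s,T_-)\big)\,dm_j(y).
\end{align*}
The right sides continue both functions to $\mathcal S_\alpha$. These continuations agree on overlaps, and the sectors cover $\Re s>0$.

Finally take $\alpha=0$ and let $s\downarrow0$. By dominated convergence,
\[
\frac1{\pi i}\log Z(0)=\frac1{\sqrt\pi}\int_0^\infty\frac{\Theta^H(T)}{\sqrt T}\,dT+\frac1{\sqrt\pi}\sum_j\int\!\!\int_{T_-}^{T_+}\frac{\Theta_j^H(T)}{\sqrt T}\,dT\,dm_j(y).
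\]
By \eqref{e:sum} and \eqref{e:change}, the right side is $\pi^{-1/2}\int_0^\infty t^{-1/2}\Theta(t)\,dt=\eta(\Dd)$.
\end{proof}

\section{Cusp contributions}\label{s8}

We return to the group of the introduction and prove Theorem \ref{t:cusp}. For part (1) it suffices to show that the terms with $\bM\ne\bG$ in (B) vanish.

In case (a), the real split center of $\bM(\R)$ has dimension at least $3\dim\fa_\bM\ge\dim\fa_\bM+2$. It is contained in $\fa_R$, so Theorem \ref{t:weighted} gives the vanishing. In case (b) the group $M$ is compact, and Proposition \ref{p:unip} applies.

In case (c) the same proposition handles the diagonal torus, for which $M$ is finite. For $\bM\cong\mathrm{GL}_2$, a contributing element has the form $\gamma=\mathrm{diag}(g,\det g^{-1})$, up to a permutation, with $\det g=\pm1$. Its eigenvalues are congruent to $1$ modulo $N\geq3$, so $\det g=1$. Then $\theta g={}^tg^{-1}$ is conjugate to $g$ under $\mathrm{SO}(2)$, and Proposition \ref{p:unip} applies again.

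For part (2), we have $G=\mathrm{SL}_2(\C)\times\mathrm{SL}_2(\R)$. We scale the Killing metric so that $\mathbb H^2$ has curvature $-1$. Then $\mathbb H^3$ has curvature $-1/2$. For an odd integer $m>0$, let $E_m$ be the graded module for $\mathrm{SL}_2(\R)$ in which $\mathrm{SO}(2)$ has weights $m+1$ and $m-1$. Let $\C^2$ be the spinor module for $\mathrm{SL}_2(\C)$. We take $\chi$ trivial and
\[
V=\C^2\otimes E_m,\qquad c(Z_1+Z_2)=c(Z_1)\otimes\omega+1\otimes c(Z_2).
\]
The units of $\mathbb F$ congruent to $1$ modulo $N$ form an infinite cyclic group. Let $\varepsilon$ be a generator, with complex image $\varepsilon_1$ and real image $\varepsilon_2$, chosen so that $|\varepsilon_2|>1$. Put $\vartheta=\arg\varepsilon_1$. Since $\varepsilon$ generates $\mathbb F$, we have $\sin\vartheta\ne0$.

The only proper Levi subgroup is the diagonal torus $\bM$. The coefficient $a^\bM(S,\gamma)$ is a constant volume. The group $K_f$ is normal in the standard maximal compact subgroup. So $\Ff_\bP$ is a positive constant at the elements $\gamma_p=\mathrm{diag}(\varepsilon^p,\varepsilon^{-p})$, $p\in\mathbb Z$, and it is zero at the other rational points. For $p\ne0$ we have $R=\bM(\R)$, so $\dim\fa_R=2$ and $\ind_V(\gamma_p)=0$. Hence $Z_H$ involves only classes which meet no proper parabolic subgroup.

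We compute $J_\bM(\gamma_p,f_\phi)$ from \eqref{e:pre}. Formula \eqref{e:B} gives $B_Q=0$ for a Borel subgroup in the complex factor, and $B_Q^2=m^2/4$ for one in the real factor. So only the former contributes to \eqref{e:const}, and $n_0$ is tangent to $\mathbb H^3$. There is a single flag, with $n_1$ tangent to $\mathbb H^2$ and $b_1=m/2$. The module $E'$ is $V$, with the grading $\pm ic(n_0)\otimes1$. As $m$ is odd, the center of $\mathrm{SL}_2(\R)$ acts trivially on it. Hence $I_{E'}(\gamma_p')$ is $i\sin(|p|\vartheta)$ times a nonzero real constant, whose absolute value does not depend on $m$.

From $|\varepsilon_1|^2|\varepsilon_2|=1$ we get
\[
|\kappa_1|\,l(\gamma_p)=2|p|\log|\varepsilon_2|,\qquad l(\gamma_p)=\sqrt6\,|p|\log|\varepsilon_2| .
\]
Put $q=|\varepsilon_2|^{-m}$ and $q'=q^{\sqrt{3/2}}$. By \eqref{e:Phi1} and Theorem \ref{t:eta},
\begin{equation}\label{e:defect}
\eta(\Dd)-\frac1{\pi i}\log Z_H(0)=C\sum_{p=1}^\infty\frac{\sin p\vartheta}p\,(q^p-q'^p)
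=C\int_{q'}^q\frac{\sin\vartheta\;dx}{1-2x\cos\vartheta+x^2},
\end{equation}
where $C\neq0$ is real and $|C|$ does not depend on $m$. The right side is never zero, and it tends to zero as $m\to\infty$. For all large odd $m$ it therefore does not lie in $2\mathbb Z$, and $e^{\pi i\eta(\Dd)}\ne Z_H(0)$. This completes the proof of Theorem \ref{t:cusp}.

\end{document}
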